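\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\zo}{\{0,1\}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Lap}{\mathcal{L}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Mono}{\mathsf{Mono}}
\newcommand{\Unate}{\mathsf{Unate}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Tal}{\mathrm{Tal}}
\newcommand{\Maj}{\mathrm{Maj}}
\newcommand{\Bad}{\mathsf{Bad}}
\newcommand{\Dyes}{\mathcal{D}_{\mathrm{yes}}}
\newcommand{\Dno}{\mathcal{D}_{\mathrm{no}}}
\newcommand{\fyes}{f_{\mathrm{yes}}}
\newcommand{\fno}{f_{\mathrm{no}}}

\title{Nearly Tight Bounds on Tolerant Testers\\ for Monotonicity and Unateness}
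\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the non-adaptive query complexity of $(\eps_1,\eps_2)$-tolerant testing of
monotonicity and of unateness is $2^{\widetilde\Theta(n^{1/4})}$, for all constants
$0<\eps_1<\eps_2<1/2$. More generally, we give
\begin{itemize}
\item A non-adaptive algorithm that estimates the distance to either property within $\pm\gamma$
using $n^{O(n^{1/4}/\gamma)}$ queries;
\item Non-adaptive upper and lower bounds whose exponents agree up to polylogarithmic factors
whenever $\eps_2\geq 1/\poly(n)$ is bounded away from $1/2$ and $\eps_1/\eps_2$ is bounded away
from $1$;
\item An $n^{\Omega(\log(1/\gamma))}$-query lower bound for \emph{adaptive} algorithms that
estimate the distance to monotonicity within $\pm\gamma$.
\end{itemize}
For a constant gap, the best previous upper bound was $2^{\widetilde O(\sqrt n)}$, even with
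adaptivity. A $2^{\Omega(n^{1/4})}$ non-adaptive lower bound was proved for some small constants
$\eps_1,\eps_2$ by Chen, De, Li, Nadimpalli and Servedio, who asked for the correct exponent.
\end{abstract}

\section{Introduction}

A function $f:\zo^n\to\zo$ is \emph{monotone} if raising an input bit never lowers its value, and
it is \emph{unate} if $x\mapsto f(x\oplus r)$ is monotone for some $r\in\zo^n$. We study testers
for these properties under the uniform distribution. In the standard model, which for these
problems goes back to \cite{GGLRS00}, both are essentially understood. For constant distance,
monotonicity can be tested with $\widetilde O(\sqrt n)$ non-adaptive queries \cite{KMS18} and
needs $n^{1/2-o(1)}$ queries even adaptively \cite{CCCPS25}, while unateness has query complexity
$\widetilde\Theta(n^{2/3})$ \cite{CWX17,CW19}.

\medskip\noindent{\bf Tolerant Testing.}
An \emph{$(\eps_1,\eps_2)$-tolerant tester} \cite{PRR06} must accept functions at distance at most
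$\eps_1$ from the property and reject functions at distance at least $\eps_2$, in each case with
probability at least $2/3$. We call $\gamma=\eps_2-\eps_1$ the \emph{gap}. Testing with gap
$\gamma$ amounts to estimating the distance with additive error about $\gamma$. The following was
known.

\begin{itemize}
\item {\bf Upper Bounds:} Agnostic learning \cite{BT96,KKMS08,FKV17} gives testers with
$2^{\widetilde O(\sqrt n/\gamma)}$ queries, and for monotonicity Lange and Vasilyan \cite{LV23}
achieved the same running time. Pallavoor, Raskhodnikova and Waingarten \cite{PRW22} showed that
$\poly(n,1/\eps_2)$ queries suffice for monotonicity when
$\eps_1\le\eps_2/\widetilde O(\sqrt n)$.

\item {\bf Non-Adaptive Lower Bounds:} For both properties, \cite{PRW22} proved a
$2^{n^\kappa}$ lower bound with $\eps_1\approx n^{\kappa-1}$ and $\eps_2\approx n^{-1/2}$, for
each $0<\kappa<1/2$. Chen, De, Li, Nadimpalli and Servedio \cite{CDLNS24} proved that for each
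$\eps\geq1/\sqrt n$ there exist $\eps_1,\eps_2$, with $\eps_1$ and the gap both $\Theta(\eps)$,
for which $2^{\Omega(n^{1/4}/\sqrt\eps)}$ queries are needed. They asked where the truth lies
between $2^{n^{1/4}}$ and $2^{\sqrt n}$ for constant $\eps$. Their corresponding question for
$k$-juntas was answered by Nadimpalli and Patel \cite{NP24}, the answer being
$2^{\widetilde\Theta(\sqrt k)}$.

\item {\bf Adaptive Lower Bounds:} For monotonicity we know of no bound beyond those for standard
testing. For unateness there is an $\widetilde\Omega(n)$ bound \cite{LW19}, and for $k$-juntas
there is a $k^{\Omega(\log(1/\gamma))}$ bound of Chen and Patel \cite{CP23}.
\end{itemize}

\subsection{Our Results}

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{@{}lll@{}}
\toprule
 & Prior Work & This Work\\
\midrule
Upper bound & $2^{\widetilde O(\sqrt n)}$ (learning) & $2^{O(n^{1/4}\log n)}$, non-adaptive\\
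Non-adaptive lower bound & $2^{\Omega(n^{1/4})}$, some $\eps_1,\eps_2$ \cite{CDLNS24}
 & $2^{\Omega(n^{1/4})}$, all $\eps_1,\eps_2$\\
Adaptive lower bound & $n^{1/2-o(1)}$ \cite{CCCPS25}
 & $n^{\Omega(\log(1/\gamma))}$, some $\eps_1,\eps_2$\\
\bottomrule
\end{tabular}
\caption{Tolerant monotonicity testing for constants $0<\eps_1<\eps_2<1/2$ with gap $\gamma$. The
first two rows also hold for unateness.}
\end{table}

Our main result answers the question of \cite{CDLNS24}.

\begin{theorem}[Tolerant testing at constant distances]\label{thm:main}
For all constants $0<\eps_1<\eps_2<1/2$, the non-adaptive query complexity of
$(\eps_1,\eps_2)$-tolerant testing of monotonicity, and of unateness, is at least
$2^{\Omega(n^{1/4})}$ and at most $2^{O(n^{1/4}\log n)}$.
\end{theorem}

This is a special case of the next two theorems, in which $\eps_1,\eps_2$ may depend on $n$. Put
\[
\Lambda:=\min\Big\{\sqrt n,\ \frac{n^{1/4}}{\sqrt{\eps_2}}\Big\},
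\qquad
\tau:=\frac{\eps_1}{\eps_2}\cdot\Lambda .
\]

\begin{theorem}[Upper bounds on tolerant testers]\label{thm:upper}
Let $0\le\eps_1<\eps_2\le1/2$ and $\gamma=\eps_2-\eps_1$. Monotonicity and unateness have
non-adaptive $(\eps_1,\eps_2)$-tolerant testers that make
\begin{enumerate}
\item[(i)] $n^{O(\Lambda\eps_2/\gamma)}\cdot\poly(1/\gamma)\le n^{O(n^{1/4}/\gamma)}$ queries;
\item[(ii)] $2^{O((1+\tau)\log^5(n/\eps_2))}$ queries, if $\eps_1\le(1-c)\eps_2$ for a constant
$c>0$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Lower bounds on non-adaptive tolerant testers]\label{thm:lower}
For every constant $c>0$ there is a constant $c'>0$ with the following property. For all
$0<\eps_1<\eps_2$ with $2^{-n/2}\le\eps_2\le1/2-c$, every non-adaptive $(\eps_1,\eps_2)$-tolerant
tester for monotonicity or unateness makes at least $2^{c'\tau}/(4\sqrt n)$ queries.
\end{theorem}

Thus, when $1/\poly(n)\le\eps_2\le1/2-c$ and $\eps_1\le(1-c)\eps_2$, the logarithm of the
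non-adaptive query complexity is $1+\tau$ up to factors polylogarithmic in $n$.
Theorem~\ref{thm:lower} contains the lower bound of \cite{CDLNS24}, and that of \cite{PRW22} up to
a constant in the exponent. Theorem~\ref{thm:upper}(i) shows that no construction can improve the
exponent $n^{1/4}/\sqrt\eps$ of \cite{CDLNS24}, for their parameters, by more than a factor
$O(\log n)$. Another consequence is that for constant $\eps_2$, the largest $\eps_1$ that a
quasi-polynomial non-adaptive tester can tolerate is $\widetilde\Theta(n^{-1/4})$.

We do not determine the adaptive query complexity, but we show that it is not $\poly(n,1/\gamma)$.

\begin{theorem}[Lower bounds on adaptive tolerant testers]\label{thm:adaptive}
For every $\gamma$ with $2^{-n^{1/10}}\le\gamma\le2^{-64}$ there are $\eps_1<\eps_2<1/2$ with
$\eps_2-\eps_1\geq\gamma$ such that every $(\eps_1,\eps_2)$-tolerant tester for monotonicity,
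adaptive or not, makes $n^{\Omega(\log(1/\gamma))}$ queries.
\end{theorem}

\subsection{Techniques}

Our testers do not learn the function. They evaluate, at a few random points, an approximate
solution of a convex program with $2^n$ variables. The program looks for a real-valued $g$ close
to $f$, and it replaces the constraint that $g$ be monotone by a penalty on the squares of the
decreases of $g$ along edges. The directed Poincar\'e inequality of Fei and Ferreira Pinto Jr.\
\cite{FF25} (see also \cite{Fer24}) shows that a penalty of \emph{constant} weight is enough for
constant accuracy. Optimizing over nearly monotone real functions and then rounding is also the
plan of \cite{LV23}, who work in the space of polynomials of degree about $\sqrt n$.

Three observations give the exponent $n^{1/4}$. First, the program is $O(1)$-smooth in the norm
whose square is $\|g\|_2^2$ plus the total influence of $g$, and a monotone Boolean function has
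norm $O(n^{1/4})$ because its total influence is $O(\sqrt n)$. Second, Nesterov's accelerated
method \cite{Nes83} needs a number of steps proportional to this norm, rather than to its square.
Third, a gradient step in this norm applies an average of noise operators, which can be replaced
by an average over $O(n^3)$ fixed shifts. Each step therefore multiplies the number of values of
$f$ needed at a point by only $\poly(n)$. We then unroll the iteration, as Parnas and Ron
\cite{PR07} do for distributed algorithms. The queries do not depend on an orientation $r$, so
unateness comes at almost no extra cost.

For Theorem~\ref{thm:lower} we start from the gadget of \cite{PRW22}, with the yes and no
labelings used in \cite{CDLNS24}. It is hard at distance $\Theta(1/\sqrt m)$ on $O(m)$ variables.
Chen et al.\ reach larger distances by building Talagrand's DNF \cite{Tal96} into the gadget. We
instead feed independent gadgets into a noise-sensitive monotone function, in the manner of
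O'Donnell's hardness amplification \cite{OD04}, and this reaches any distance below $1/2$.
Theorem~\ref{thm:adaptive} also uses random terms. An adaptive tester can discover a term, so we
hide small subsets of variables inside each term and make the distance depend on how their labels
are paired.

\section{Preliminaries}

Throughout, $n$ is sufficiently large and expectations over $\zo^n$ are uniform. We write $|x|$
for the Hamming weight of $x$, $x_A$ for its restriction to $A$, and $x^{\oplus i}$ for $x$ with
bit $i$ flipped. For Boolean $f,g$ let $\dist(f,g)=\Pr[f\neq g]$; the distances $\dist(f,\Mono)$
and $\dist(f,\Unate)$ are minima over monotone and unate Boolean functions. A pair $x<y$ is
\emph{violated} by $f$ if $f(x)>f(y)$. Let $z_+=\max(z,0)$ and $z_-=\max(-z,0)$.

We use basic Fourier analysis \cite{OD14}, with $\langle g,h\rangle=\E[gh]$ and characters
$\chi_S(x)=\prod_{i\in S}(2x_i-1)$. For $g:\zo^n\to\R$ define
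\[
\partial_ig(x)=\frac{g(x^{i\to1})-g(x^{i\to0})}2,\qquad
\En(g)=\sum_i\E\big[(\partial_ig)^2\big],\qquad
\En^-(g)=\sum_i\E\big[(\partial_ig)_-^2\big].
\]
The Laplacian $\Lap$ is given by $\Lap\chi_S=|S|\chi_S$, so that
$\langle g,\Lap h\rangle=\sum_i\E[\partial_ig\,\partial_ih]$ and
$\En(g)=\langle g,\Lap g\rangle\le n\|g\|_2^2$. The functional $\En^-$ is convex, and the gradient
of $\frac12\En^-$ at $g$ is the function $x\mapsto-\sum_i(2x_i-1)(\partial_ig(x))_-$. To
\emph{clip} $g$ is to replace it by $\min(1,\max(0,g))$; this increases neither $\En$ nor $\En^-$.

For Boolean $G$ let $\Stab_\rho(G)=1-2\Pr[G(x)\neq G(y)]$, where $x,y$ are $\rho$-correlated.
This equals $\sum_S\rho^{|S|}\widehat{G_\pm}(S)^2$, where $G_\pm=2G-1$.

\begin{fact}\label{fact:energy}
If $h:\zo^n\to\zo$ is monotone then $\En(h)=\frac12\sum_i\widehat h(\{i\})\le\sqrt n/4$.
\end{fact}

\begin{fact}\label{fact:harris}
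If $g$ is a nondecreasing and $H$ a nonincreasing Boolean function on a cube, and $p=\E H$, then
$\Pr[g\neq H]\geq\min(p,1-p)$.
\end{fact}

Fact~\ref{fact:energy} follows from Cauchy--Schwarz and Parseval. Fact~\ref{fact:harris} follows
from Harris' inequality $\E[gH]\le\E[g]\,\E[H]$ \cite{Har60}.

\subsection{Testers from Local Statistics}

Let $\Sigma\subseteq\zo^n$. A map $f\mapsto\phi_f$ between functions on $\zo^n$ is
\emph{$\Sigma$-local} if $\phi_f(x)$ is determined by $x$ and the values $f(x\oplus z)$,
$z\in\Sigma$.

\begin{lemma}\label{lem:stat}
Let $f\mapsto\phi_f$ be $\Sigma$-local with $0\le\phi_f\le B$. Suppose that $\E\phi_f\le a$
whenever $\dist(f,\Mono)\le\eps_1$, and $\E\phi_f\geq a+\eta$ whenever
$\dist(f,\Mono)\geq\eps_2$. Then monotonicity and unateness have non-adaptive
$(\eps_1,\eps_2)$-tolerant testers that make $O(nB^2/\eta^2)\cdot|\Sigma|$ queries.
\end{lemma}

\begin{proof}
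Draw $O(nB^2/\eta^2)$ uniform points $x$ and query $f$ on each set $x\oplus\Sigma$. Let
$f_r(x)=f(x\oplus r)$. The answers determine $\phi_{f_r}(x\oplus r)$ for every sample $x$ and
every $r\in\zo^n$. By Hoeffding's inequality and a union bound, with probability at least $0.9$
all $2^n$ empirical means are within $\eta/3$ of $\E\phi_{f_r}$. For monotonicity, accept if the
mean for $r=0$ is at most $a+\eta/2$. For unateness, accept if this holds for some $r$, which is
correct because $\dist(f,\Unate)=\min_r\dist(f_r,\Mono)$.
\end{proof}

\section{Local Convex Optimization on the Hypercube}

We first record the directed Poincar\'e inequality of \cite{FF25}. It is proved there by means of
a directed heat flow; here is a short proof by induction.

\begin{proposition}[\cite{FF25}]\label{prop:poincare}
For every $g:\zo^n\to\R$ there is a monotone $h:\zo^n\to\R$ with $\|g-h\|_2^2\le\En^-(g)$.
\end{proposition}

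\begin{proof}
The case $n=0$ is trivial. Let $g_0,g_1$ be the restrictions of $g$ to $x_n=0,1$, and let
$h_0,h_1$ be given by induction. Put $u=(h_0-h_1)_+/2$. Let $h$ have the restrictions
\[
h_0-u=\min\big(h_0,\tfrac{h_0+h_1}2\big),\qquad h_1+u=\max\big(h_1,\tfrac{h_0+h_1}2\big).
\]
Both are monotone and the first is at most the second, so $h$ is monotone. Since
$u(h_0-h_1)=2u^2$, we have pointwise
\[
\frac{(g_0-h_0+u)^2+(g_1-h_1-u)^2}2-\frac{(g_0-h_0)^2+(g_1-h_1)^2}2
=u(g_0-g_1)-u^2\le\frac{(g_0-g_1)_+^2}4 .
\]
The right side is $(\partial_ng)_-^2$. Taking expectations completes the induction.
\end{proof}

For $0<s\le2$ let $M=I+s\Lap$ and $\|g\|_M^2=\langle g,Mg\rangle=\|g\|_2^2+s\En(g)$. The next
lemma sparsifies $M^{-1}$ by the sampling argument of Alon and Roichman \cite{AR94}.

\begin{lemma}\label{lem:sparse}
The operator $M^{-1}$ is an average of noise operators $\mathrm T_\rho$ with $\rho\in[0,1]$. There
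is a multiset $\Gamma$ of $O(n^3)$ strings such that the operator
$Pg(x)=\E_{z\sim\Gamma}[g(x\oplus z)]$ satisfies $\frac12M^{-1}\preceq P\preceq\frac32M^{-1}$.
\end{lemma}

\begin{proof}
Let $\rho=U^s$ with $U$ uniform in $[0,1]$. Then $\E\rho^{|S|}=1/(1+s|S|)$, so
$M^{-1}=\E\,\mathrm T_\rho$. Given $\rho$, let the bits of $z$ be independent, each equal to $1$
with probability $(1-\rho)/2$. Let $\Gamma$ consist of independent copies of $z$. The eigenvalue
of $P$ on $\chi_S$ is an average of $|\Gamma|$ independent signs with mean
$1/(1+s|S|)\geq1/(1+2n)$. For a suitable $|\Gamma|=O(n^3)$, Hoeffding's inequality and a union
bound show that with probability at least $0.99$ all $2^n$ eigenvalues are within $1/(2+4n)$ of
their means.
\end{proof}

Call a convex differentiable functional $\Phi$ on $\R^{\zo^n}$ \emph{$\beta$-smooth} if for all
$g,v$,
\[
\Phi(g+v)\le\Phi(g)+\langle\nabla\Phi(g),v\rangle+\tfrac\beta2\|v\|_M^2 .
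\]
Our functionals depend on $f$. We say that $\Phi$ has a \emph{local gradient} if
$\nabla\Phi(g)(x)$ is determined by $x$, $f(x)$, and the values of $g$ at $x$ and its neighbors.

\begin{proposition}\label{prop:descent}
Let $\Phi$ be $\beta$-smooth with a local gradient, let $f\mapsto g_0$ be $\Sigma_0$-local with
$0\in\Sigma_0$, and let $T\geq1$. There is a $\Sigma$-local map $f\mapsto g_T$, with
$|\Sigma|\le n^{O(T)}|\Sigma_0|$, such that for every $h:\zo^n\to\R$,
\[
\Phi(g_T)\le\Phi(h)+\frac{6\beta\,\|h-g_0\|_M^2}{T^2}.
\]
\end{proposition}

\begin{proof}
We run Nesterov's method \cite{Nes83}, in the three-sequence form of \cite{Tse08}, with the
preconditioner $P$ of Lemma~\ref{lem:sparse}. Let $v_0=g_0$, $\theta_t=2/(t+2)$,
$\eta_t=(t+1)/(3\beta)$, and
\[
y_t=(1-\theta_t)g_t+\theta_tv_t,\qquad
v_{t+1}=v_t-\eta_tP\nabla\Phi(y_t),\qquad
g_{t+1}=(1-\theta_t)g_t+\theta_tv_{t+1}.
\]
Each step multiplies the number of shifts needed by at most $(|\Gamma|+1)(n+1)$, which gives the
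bound on $|\Sigma|$.

For the convergence, let $\|v\|_*^2=\langle v,P^{-1}v\rangle$, so that
$\frac23\|v\|_M^2\le\|v\|_*^2\le2\|v\|_M^2$. Write $G=\nabla\Phi(y_t)$ and
$e_t=\Phi(g_t)-\Phi(h)$. We have
\[
g_{t+1}-y_t=\theta_t(v_{t+1}-v_t)=(1-\theta_t)(g_t-y_t)+\theta_t(h-y_t)+\theta_t(v_{t+1}-h).
\]
Smoothness at $y_t$, followed by convexity, therefore gives
\[
e_{t+1}\le(1-\theta_t)e_t+\theta_t\langle G,v_{t+1}-h\rangle
+\tfrac{3\beta}4\theta_t^2\|v_{t+1}-v_t\|_*^2 .
\]
Since $\eta_tG=P^{-1}(v_t-v_{t+1})$,
\[
2\eta_t\langle G,v_{t+1}-h\rangle=\|v_t-h\|_*^2-\|v_{t+1}-h\|_*^2-\|v_{t+1}-v_t\|_*^2 .
\]
Also $\frac{3\beta}4\theta_t^2\le\theta_t/(2\eta_t)$. Substituting and multiplying by
$(t+1)(t+2)$ yields
\[
(t+1)(t+2)e_{t+1}\le t(t+1)e_t+3\beta\big(\|v_t-h\|_*^2-\|v_{t+1}-h\|_*^2\big).
\]
Summing over $t<T$ gives $T(T+1)e_T\le3\beta\|g_0-h\|_*^2\le6\beta\|g_0-h\|_M^2$.
\end{proof}

\section{Upper Bounds on Tolerant Testers for Monotonicity and Unateness}

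\subsection{A Tester for Every Gap}

Let $\delta=\gamma/(6\eps_2)\le1/6$. Let $\psi$ be the Huber function, equal to $z^2/(2\delta)$ for
$|z|\le\delta$ and to $|z|-\delta/2$ otherwise. Define
\[
\Phi(g)=\E\big[\psi(g-f)\big]+\frac1{2\delta}\En^-(g).
\]
This functional is convex and has a local gradient. It is $(1/\delta)$-smooth for $M=I+\Lap$,
because $\psi$ and $z\mapsto z_-^2/(2\delta)$ have $(1/\delta)$-Lipschitz derivatives. Its minimum
is close to the distance to monotonicity:

\begin{lemma}\label{lem:relax}
If $h$ is a monotone Boolean function then $\Phi(h)\le\dist(f,h)$. For every $g:\zo^n\to\R$ we
have $\Phi(g)\geq(1-2\delta)\dist(f,\Mono)$.
\end{lemma}

\begin{proof}
The first claim holds because $\En^-(h)=0$ and $\psi(z)\le|z|$. For the second, let $h$ be the
real-valued monotone function that Proposition~\ref{prop:poincare} associates with $g$. Pointwise,
\[
|h-f|\le|g-f|+|g-h|\le\psi(g-f)+\frac\delta2+\frac{(g-h)^2}{2\delta}+\frac\delta2,
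\]
and so $\E(|h-f|-\delta)_+\le\Phi(g)$. Let $\theta$ be uniform in $[\delta,1-\delta]$. The
monotone Boolean function $\mathbf 1\{h\geq\theta\}$ differs from $f$ at $x$ with probability at
most $(|h(x)-f(x)|-\delta)_+/(1-2\delta)$. Averaging over $x$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}(i)]
Apply Proposition~\ref{prop:descent} with $T=\lceil15\Lambda\eps_2/\gamma\rceil$, starting from
$g_0=0$ if $\eps_2\geq1/\sqrt n$ and from $g_0=f$ otherwise. Let $g$ be $g_T$ clipped, so that
$\Phi(g)\le\Phi(g_T)$. Put
\[
\phi_f(x)=\psi\big(g(x)-f(x)\big)+\frac1{2\delta}\sum_i(\partial_ig(x))_-^2 .
\]
Then $\E\phi_f=\Phi(g)$ and $0\le\phi_f\le n/\delta$, and $f\mapsto\phi_f$ is $\Sigma$-local with
$|\Sigma|\le n^{O(T)}$.

If $\dist(f,\Mono)\geq\eps_2$, Lemma~\ref{lem:relax} gives $\Phi(g)\geq\eps_2-\gamma/3$. Suppose
instead that $\dist(f,h)\le\eps_1$ for a monotone Boolean $h$. By Fact~\ref{fact:energy},
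$\|h\|_M^2\le2\sqrt n$; also $\|h-f\|_M^2\le(n+1)\eps_1\le2n\eps_2$. For either starting point,
then, $\|h-g_0\|_M^2\le2\eps_2\Lambda^2$. Hence
\[
\Phi(g)\le\eps_1+\frac{12\eps_2\Lambda^2}{\delta T^2}
=\eps_1+\frac{72\eps_2^2\Lambda^2}{\gamma T^2}\le\eps_1+\frac\gamma3 .
\]
Lemma~\ref{lem:stat} with $\eta=\gamma/3$ completes the proof.
\end{proof}

For monotonicity this tester also uses only $n^{O(T)}\poly(1/\gamma)$ arithmetic operations, since
$\Gamma$ can be drawn at random and $g_T(x)$ can be computed by recursion.

\subsection{A Faster Tester When $\eps_1\ll\eps_2$}

To gain the factor $\eps_1/\eps_2$ in the exponent we use a weaker penalty, and we certify
closeness to monotonicity by a stronger isoperimetric inequality. Give the edge
$\{x,x^{\oplus i}\}$ the weight $(\partial_ig(x))_-$. An \emph{assignment} $\sigma$ gives each
edge to one of its two endpoints. Let $a_\sigma(x)$ be the Euclidean norm of the weights of the
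edges given to $x$, and let
\[
\Tal(g)=\min_\sigma\E[a_\sigma].
\]
We use the robust directed Talagrand inequality of Khot, Minzer and Safra \cite{KMS18}, in the
form without logarithms given in \cite[Theorem~2.7]{PRW22}. In our notation it says that there is
an absolute constant $C_0$ with
\begin{equation}\label{eq:kms}
\dist(g,\Mono)\le C_0\Tal(g)\qquad\text{for every }g:\zo^n\to\zo .
\end{equation}

\begin{lemma}\label{lem:kms}
Let $C_1=C_0(2+\ln n)$. For Boolean $f$ and $g:\zo^n\to[0,1]$,
\[
\dist(f,\Mono)\le\|f-g\|_1+C_1\Tal(g).
\]
\end{lemma}

\begin{proof}
Let $g_\theta=\mathbf 1\{g\geq\theta\}$ with $\theta$ uniform in $[0,1]$, so that
$\E_\theta\dist(f,g_\theta)=\|f-g\|_1$. Fix an optimal $\sigma$ for $g$ and a point $x$. Write
$a=a_\sigma(x)$ and $u=|\theta-g(x)|$. An edge at $x$ that is violated by $g_\theta$ has weight at
least $u/2$ for $g$. So among the edges given to $x$, at most $\min(n,4a^2/u^2)$ are violated by
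$g_\theta$, and none is if $u>2a$. Each of them has weight $1/2$ for $g_\theta$. The expected norm
at $x$ for $g_\theta$ is therefore at most
\[
2\int_0^{2a}\min\big(\sqrt n/2,\ a/u\big)\,du=a(2+\ln n).
\]
Now apply \eqref{eq:kms} to each $g_\theta$ and use the triangle inequality.
\end{proof}

Next we approximate $\Tal(g)$ locally, by the peeling procedure that \cite{PR07} use for vertex
cover.

\begin{lemma}\label{lem:peel}
For $g:\zo^n\to[0,1]$ and an integer $R\geq1$ one can define $w:\zo^n\to[0,\sqrt n]$, with $w(x)$
determined by $x$ and the values of $g$ within distance $R$ of $x$, so that
\[
\Tal(g)\le2\,\E w+2^{-R}\sqrt n\qquad\text{and}\qquad\E w\le4R\,\Tal(g).
\]
\end{lemma}

\begin{proof}
Let $\omega_j=2^{-j}\sqrt n$. The \emph{degree} of a vertex is the Euclidean norm of the weights
of its remaining edges. In round $j=1,\dots,R$, delete the set $V_j$ of all vertices of degree at
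least $\omega_j$, together with their edges, and put $w=\omega_j$ on $V_j$. Put $w=0$ on the
surviving vertices. At the start of round $j$ all degrees are at most $2\omega_j$.

Give each edge to the endpoint deleted first, arbitrarily if there is a tie or both survive. Then
$a_\sigma\le2w+\omega_R$ everywhere, which proves the first inequality.

For the second, take any $\sigma$. Among the edges present at the start of round $j$, let $b(x)$
be the norm of the weights of those given to $x$, so that $b(x)\le\min(a_\sigma(x),2\omega_j)$.
These edges have total squared weight at least $\omega_j^2|V_j|/2$. Hence
$\omega_j^2|V_j|/2\le\sum_xb(x)^2\le2\omega_j\sum_xa_\sigma(x)$, that is,
$\omega_j|V_j|\le4\sum_xa_\sigma(x)$. Sum over $j$.
\end{proof}

Let $\lambda=5\sqrt n/\eps_2$, let $0<K\le1$, and let $g^\star$ be the unique minimizer of
\[
\Psi(g)=\frac12\|g-f\|_2^2+\frac1{2\lambda}\En(g)+\frac K2\En^-(g).
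\]
Clipping does not increase $\Psi$, so $0\le g^\star\le1$. The proof of the next lemma borrows a
device from elliptic equations with $L^1$ data \cite{BG89}: test the equation against a slowly
growing function of its solution.

\begin{lemma}\label{lem:L1}
If $\eps_1>0$ and $\dist(f,\Mono)\le\eps_1$, then
\[
\|g^\star-f\|_1\le2\eps_1+\frac{\eps_2}{10}\qquad\text{and}\qquad
\Tal(g^\star)\le\eps_1\sqrt{\frac{2\ln(1+1/\eps_1)}K}.
\]
\end{lemma}

\begin{proof}
Let $h$ be a monotone Boolean function with $\dist(f,h)\le\eps_1$, and let
$\tilde h=(I+\Lap/\lambda)^{-1}h$. By Lemma~\ref{lem:sparse}, $\tilde h$ is an average of
functions $\mathrm T_\rho h$. It is therefore monotone, takes values in $[0,1]$, and has the same
mean as $h$. Since $h$ is Boolean, Fact~\ref{fact:energy} gives
\begin{equation}\label{eq:smooth}
\|h-\tilde h\|_1=2\langle h,h-\tilde h\rangle\le2\En(h)/\lambda\le\eps_2/10 .
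\end{equation}
Put $u=g^\star-\tilde h$. Subtracting the equation $\tilde h-h+\Lap\tilde h/\lambda=0$ from
$\nabla\Psi(g^\star)=0$ shows that for every $v$,
\begin{equation}\label{eq:test}
\langle u,v\rangle+\frac1\lambda\sum_i\E[\partial_iu\,\partial_iv]
+K\sum_i\E\big[(\partial_ig^\star)_-\cdot(-\partial_iv)\big]=\langle f-h,v\rangle
\le\eps_1\|v\|_\infty .
\end{equation}
Take $v=\xi(u)$, where $\xi$ is nondecreasing and $\xi(0)=0$. Wherever $\partial_ig^\star<0$ we
have $-\partial_iu\geq(\partial_ig^\star)_-$, because $\tilde h$ is monotone. So all three terms
on the left of \eqref{eq:test} are nonnegative.

The choice $\xi=\mathrm{sign}$ gives $\|u\|_1\le\eps_1$. With \eqref{eq:smooth} this proves the
first claim.

Now choose $\xi(z)=\mathrm{sign}(z)\ln(1+|z|/\eps_1)$, whose derivative is $1/(\eps_1+|z|)$. Since
$|u|\le1$, the mean value theorem and \eqref{eq:test} give
\[
K\sum_i\E_x\left[\frac{(\partial_ig^\star(x))_-^2}{\eps_1+\max(|u(x)|,|u(x^{\oplus i})|)}\right]
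\le\eps_1\ln(1+1/\eps_1).
\]
Let $\sigma$ give each edge to the endpoint at which $|u|$ is larger. By Cauchy--Schwarz,
\[
(\E a_\sigma)^2\le\E\big[\eps_1+|u|\big]\cdot\E\Big[\frac{a_\sigma^2}{\eps_1+|u|}\Big]
\le2\eps_1\cdot\frac{\eps_1\ln(1+1/\eps_1)}K. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}(ii)]
Write $\ell=\log(n/\eps_2)$. We may assume $\eps_1\geq\eps_2/\sqrt n$, since raising $\eps_1$ to
this value only makes the task harder and leaves $\tau\le1$. Set $K=C\ell^5(\eps_1/\eps_2)^2$ for
a large absolute constant $C$. If $K>1$ then $\Lambda=O(\tau\ell^{5/2})$, and part (i) already
gives the bound. So assume $K\le1$, which implies $\eps_1\le\eps_2/10$.

Let $M=I+(K+1/\lambda)\Lap$. The functional $\Psi$ is $1$-smooth and has a local gradient.
Comparing eigenvalues gives $M\preceq\kappa(I+\Lap/\lambda)$, where
\[
\kappa=1+K\min(n,\lambda)\le1+5K\Lambda^2=O(1+\tau^2\ell^5).
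\]
Since $\En^-$ is convex, it follows that
$\Psi(g)-\Psi(g^\star)\geq\|g-g^\star\|_M^2/(2\kappa)$ for all $g$. By
Proposition~\ref{prop:descent}, $\lceil7\sqrt\kappa\rceil$ steps therefore halve the $M$-distance
to $g^\star$. Start from $0$, noting that $\|g^\star\|_M^2\le1+2n$. After $O(\ell)$ such runs and a
final clipping we obtain $g:\zo^n\to[0,1]$ with $\|g-g^\star\|_2\le\zeta:=(\eps_2/n)^3$. In
particular,
\[
\Tal(g)\le\Tal(g^\star)+\sqrt{\En(g-g^\star)}\le\Tal(g^\star)+\sqrt n\,\zeta .
\]

Choose $R=O(\ell)$ with $C_12^{-R}\sqrt n\le\eps_2/10$. Let $w$ be given by Lemma~\ref{lem:peel},
and put $\phi_f=|g-f|+2C_1w$. This statistic is at most $n$, and it is $\Sigma$-local with
\[
\log|\Sigma|=O(\sqrt\kappa\,\ell\log n)=O((1+\tau)\ell^5).
\]
If $\dist(f,\Mono)\geq\eps_2$, Lemmas~\ref{lem:kms} and~\ref{lem:peel} give
$\E\phi_f\geq0.9\eps_2$. If $\dist(f,\Mono)\le\eps_1$, Lemma~\ref{lem:L1} gives
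$\Tal(g^\star)=O(\eps_2/(\sqrt C\ell^2))$. As $C_1R=O(\ell^2)$, for large $C$ we get
\[
\E\phi_f\le0.3\eps_2+\zeta+8C_1R\big(\Tal(g^\star)+\sqrt n\,\zeta\big)\le0.5\eps_2 .
\]
Lemma~\ref{lem:stat} completes the proof.
\end{proof}

\section{Lower Bounds on Non-Adaptive Tolerant Testers}

We now prove Theorem~\ref{thm:lower}. We may assume $c\le1/4$, and constants in this section may
depend on $c$. The construction has two ingredients, a gadget and an outer function.

Let $m$ be a large even integer and let $t$ be an integer with $1\le t\le\sqrt m/64$. A gadget has
variables $x_0,\dots,x_{2m}$. Draw a uniformly random set $A\subseteq[2m]$ of size $m$, let
$C=[2m]\setminus A$, and draw a uniformly random Boolean function $b$ on the middle layer of
$\zo^C$. Both $\fyes$ and $\fno$ equal $1$ if $|x_C|>m/2$ and equal $0$ if $|x_C|<m/2$. If
$|x_C|=m/2$, their values are as follows:
\begin{center}
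\begin{tabular}{@{}llcc@{}}
\toprule
Region & Condition & $\fyes(x)$ & $\fno(x)$\\
\midrule
top & $|x_A|\geq m/2+t$ & $b(x_C)$ & $b(x_C)$\\
margin & $m/2-t<|x_A|<m/2+t$ & $x_0$ & $x_0$\\
bottom & $|x_A|\le m/2-t$ & $b(x_C)$ & $1-b(x_C)$\\
\bottomrule
\end{tabular}
\end{center}
Every layer of $\zo^m$ has mass at most $1/\sqrt m$, and the middle layer has mass at least
$1/\sqrt{2m}$. So the margin has mass at most $2t/m$. Note that $\fno$ is exactly balanced.

The outer function comes from the next lemma. It combines Talagrand's DNF \cite{Tal96} with
recursive majority; the noise sensitivity of both was studied by Mossel and O'Donnell \cite{MO03}.

\begin{lemma}\label{lem:outer}
For $0<\delta\le\eps\le1/2-c$ there is a monotone $G:\zo^k\to\zo$ with $k=O(\eps^2/\delta^2)$ and
$\Stab_{1-\delta}(G)\le(1-2\eps)^2$.
\end{lemma}

\begin{proof}
Let $w=\lfloor\eps/\delta\rfloor$. We first find a monotone $D$ on $w^2$ variables with
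$1-\Stab_{1-1/w}(D)=\Omega(1)$. For bounded $w$ take a single variable. Otherwise let $D$ be an OR
of $2^w$ independent terms, each the AND of $w$ variables drawn uniformly with replacement. Let
$x,y$ be $(1-1/w)$-correlated. By Chebyshev's inequality, with probability at least $1/2$ both
$|x|$ and $|y|$ lie in $w^2/2\pm2w$ and $|x|-|x\wedge y|\geq w/8$. For such a pair, a random term
is satisfied by $y$ with probability $p=O(2^{-w})$. It is satisfied by $x$ but not by $y$ with
probability $p'\geq(|x|/w^2)^w(1-e^{-1/8})=\Omega(2^{-w})$. Thus
\[
\Pr_D[D(x)=1,\ D(y)=0]=(1-p)^{2^w}-(1-p-p')^{2^w}=\Omega(1),
\]
and some choice of $D$ works.

Let $G_0(z,x,x')=\Maj_3(z,D(x),1-D(\overline{x'}))$, where $z$ is a bit and $\overline{x'}$ is the
complement of $x'$. This function is monotone and balanced. With probability at least $1/8$, its
first and third arguments are unequal and both unchanged by the noise. Hence
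$1-\Stab_{1-1/w}(G_0)=\Omega(1)$. The function $\alpha\mapsto1-\Stab_{1-\alpha}(G_0)$ is concave
and vanishes at $0$, so $1-\Stab_{1-\delta}(G_0)=\Omega(\delta w)=\Omega(\eps)$.

Let $G_{d+1}$ be the majority of three copies of $G_d$ on disjoint variables, and put
$s_d=\Stab_{1-\delta}(G_d)$. As $G_d$ is balanced, $s_{d+1}=\frac34s_d+\frac14s_d^3$, and so
$1-s_{d+1}\geq(1+s_d/4)(1-s_d)$. As long as $s_d>(1-2\eps)^2\geq4c^2$, the quantity $1-s_d$ is
less than $4\eps$ and grows by a factor of at least $1+c^2$ in each step. Hence
$s_d\le(1-2\eps)^2$ for some $d=O(1)$. Take $G=G_d$, which has $3^d(2w^2+1)$ variables.
\end{proof}

Put $\delta=1/(256\sqrt m)$, and let $G$ be given by Lemma~\ref{lem:outer} with
$\eps=\max(\eps_2,\delta)$. A draw from $\Dyes$ is $F=G(f_1,\dots,f_k)$, where the $f_j$ are
independent copies of $\fyes$ on disjoint blocks of variables. The distribution $\Dno$ is defined
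likewise from $\fno$.

\subsection{Distance to Monotonicity and Unateness}

\begin{lemma}\label{lem:yes}
Every $F$ in the support of $\Dyes$ has $\dist(F,\Mono)\le4t\sqrt k/m$.
\end{lemma}

\begin{proof}
Change $f_j$ on its margin to $b(x_C)$, to $0$, or to $1$, and call the results $g_j$, $f_j^-$ and
$f_j^+$. Each $g_j$ is monotone, and hence so is $G(g_1,\dots,g_k)$. This function and $F$ both
lie between $G(f_1^-,\dots,f_k^-)$ and $G(f_1^+,\dots,f_k^+)$. So their distance is at most
$\widetilde G(p^+)-\widetilde G(p^-)$, where $\widetilde G$ is the multilinear extension of $G$
and $p_j^\pm=\E f_j^\pm\in[1/4,3/4]$. By Bessel's inequality in the $p$-biased cube,
\[
\sum_jp_j(1-p_j)\Big(\frac{\partial\widetilde G}{\partial p_j}\Big)^2\le\frac14 .
\]
Thus $\|\nabla\widetilde G\|_1\le2\sqrt k$ on $[1/4,3/4]^k$. Since $0\le p_j^+-p_j^-\le2t/m$, the
lemma follows.
\end{proof}

\begin{lemma}\label{lem:gadget}
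If $b$ takes each value on at least a quarter of its domain, then $\dist(\fno,\Unate)\geq\delta$.
\end{lemma}

\begin{proof}
Let $g$ be unate, and suppose first that it is nondecreasing in a set $A_0\subseteq A$ of at least
$m/2$ variables. Fix $x_C$ in the middle layer with $b(x_C)=0$. Outside the margin, $\fno$ then
agrees with the nonincreasing function $H=\mathbf 1\{|x_A|<m/2\}$. Let $p$ be the mean of $H$ after
the variables outside $A_0$ are fixed at random. For $i\in A$ we have
$|\widehat H(\{i\})|=\frac12\binom m{m/2}2^{-m}\geq1/\sqrt{8m}$. By Fact~\ref{fact:harris},
\[
\Pr[g\neq H\mid x_C]\geq\E[p(1-p)]=\sum_{S\cap A_0\neq\emptyset}\widehat H(S)^2
\geq\sum_{i\in A_0}\widehat H(\{i\})^2\geq\frac1{16}.
\]
The margin has conditional mass at most $2t/\sqrt m\le1/32$. Hence
$\dist(\fno,g)\geq\frac14\cdot\frac1{\sqrt{2m}}\cdot\frac1{32}\geq\delta$.

Otherwise $g$ is nonincreasing in at least $m/2$ variables of $A$. The same argument then applies
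to the strings $x_C$ with $b(x_C)=1$, with $1-H$ in place of $H$.
\end{proof}

The next lemma is an analogue, for distance to unateness, of the amplification theorem of
\cite{OD04}. Matchings of violated pairs play the role of hard-core sets.

\begin{lemma}\label{lem:amplify}
Let $G$ be monotone, and let $f_1,\dots,f_k$ be balanced functions on disjoint blocks with
$\dist(f_j,\Unate)\geq\delta$. Then $F=G(f_1,\dots,f_k)$ satisfies
\[
\dist(F,\Unate)\geq\tfrac12-\tfrac12\sqrt{\Stab_{1-\delta}(G)}.
\]
\end{lemma}

\begin{proof}
The hypotheses are preserved by shifts $x\mapsto x\oplus r$, so it suffices to bound the distance
to a monotone $g$. In block $j$, take a maximal matching of pairs violated by $f_j$. The unmatched
points contain no violated pair, so $f_j$ agrees on them with a monotone function. The matching
therefore covers a fraction $\delta_j\geq\delta$ of the block. Each matched pair contains one $0$
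and one $1$, so $f_j$ is balanced on the unmatched points.

Partition each block into matched pairs and unmatched singletons, and consider the product
partition. A cell is order-isomorphic to $\zo^J$, where $J$ is the set of blocks in which it uses
a pair. On the cell, $g$ is nondecreasing and $F$ is nonincreasing. By Fact~\ref{fact:harris} they
differ on at least a fraction $\frac12-\frac12|2p-1|$ of it, where $p$ is the mean of $F$ on the
cell.

For the cell of a uniform point, each $j$ lies in $J$ independently with probability $\delta_j$,
and the values $f_j$ for $j\notin J$ are independent uniform bits. Moreover $p$ is the mean of $G$
with these inputs fixed. Hence
\[
\E(2p-1)^2=\sum_S\widehat{G_\pm}(S)^2\prod_{j\in S}(1-\delta_j)\le\Stab_{1-\delta}(G),
\]
and Cauchy--Schwarz finishes the proof.
\end{proof}

By a Chernoff bound, the hypothesis of Lemma~\ref{lem:gadget} holds in all $k$ blocks except with
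probability $k\exp(-2^{\Omega(m)})$. When it does, $F\sim\Dno$ is at distance at least $\eps_2$
from unate, by Lemmas~\ref{lem:outer} and~\ref{lem:amplify}.

\subsection{Indistinguishability of $\Dyes$ and $\Dno$}

\begin{lemma}\label{lem:indist}
For any fixed $q$ queries, the distributions of the answers under $\Dyes$ and $\Dno$ are at total
variation distance at most $kq^24^{-t}$.
\end{lemma}

\begin{proof}
We follow \cite{PRW22,CDLNS24}. Let $\Bad$ be the event that, in some block, two queries agree on
$C$ while one is in the top region and the other is in the bottom region. Two such queries differ
in at least $2t$ coordinates of $[2m]$, all of which lie in $A$. For a given block and pair of
queries this has probability at most $2^{-2t}$. Hence $\Pr[\Bad]\le kq^24^{-t}$.

The event $\Bad$ depends only on the sets $A$. Fix sets for which it fails. In each block, flip
$b(u)$ for every $u$ such that some query lies in the bottom region with $x_C=u$. This preserves
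the distribution of $b$, and it turns the values of $\fyes$ at all queries into those of $\fno$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose first that $\eps_2\geq1/\sqrt n$. Let $m$ be the largest even integer at most
$c_1\sqrt n/\eps_2$. We have $k=O(\max(1,\eps_2^2m))$, so $k(2m+1)\le n$ if the constant $c_1$ is
small enough. We pad with irrelevant variables, which does not change the distances. With $c_1$
fixed, $\eps_2^2m=\Omega(1)$, and so $\sqrt k=O(\eps_2\sqrt m)$.

Let $t=\lfloor c_2\sqrt m\,\eps_1/\eps_2\rfloor$ for a small constant $c_2\le1/64$. Then
$4t\sqrt k/m\le\eps_1$, and $t\geq c'\tau-1$ for a constant $c'>0$. If $t=0$ the claimed bound is
less than $1$, so assume $t\geq1$. A tester for either property accepts $\Dyes$ with probability
at least $2/3$, by Lemma~\ref{lem:yes}, and it accepts $\Dno$ with probability at most
$1/3+o(1)$. Averaging Lemma~\ref{lem:indist} over its coins gives $kq^24^{-t}\geq1/4$. Hence
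$q\geq2^t/(2\sqrt n)\geq2^{c'\tau}/(4\sqrt n)$.

If $\eps_2<1/\sqrt n$, choose $j\le n/2$ with $\sqrt{2/n}\le2^j\eps_2<2\sqrt{2/n}$. Apply the
construction to $\lceil n/2\rceil$ variables with parameters $2^j\eps_1$ and $2^j\eps_2$; this
changes $\tau$ by a constant factor. Then replace $F$ by its AND with $j$ new variables, which
multiplies both distances by $2^{-j}$. The argument above now applies with a smaller $c'$.
\end{proof}

\section{Lower Bounds on Adaptive Tolerant Testers}

We now prove Theorem~\ref{thm:adaptive}. Let $w$ be the largest even integer with $w^4<n$. We use
an input $x$ consisting of $w$ blocks of $w^3$ bits, and one further bit $z$. Call $x$
\emph{typical} if the fraction of ones in every block lies in $1/2\pm1/w$. Let $k$ be the largest
integer for which $\mu:=2^{-k-30}$ is at least $3\gamma$. Then $k=\Omega(\log(1/\gamma))$ and
$k\le\sqrt w/2$, so
\[
N:=\binom{w/2}k\geq w^{k/2}=n^{\Omega(\log(1/\gamma))}.
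\]

Let $L=\mu2^w$. Independently for each $\ell\in[L]$, draw a term $W_\ell$ consisting of one
uniform variable from each block. Draw independent uniform $k$-subsets $S_{\ell,1},S_{\ell,2}$ of
$W_\ell$, the first within the first $w/2$ blocks and the second within the last $w/2$ blocks.
These define three disjoint subcubes of mass $2^{-w}$, which we call the \emph{pieces} of $\ell$:
\begin{itemize}
\item the \emph{roof}, on which all variables of $W_\ell$ are $1$;
\item two \emph{floors}, where on floor $j$ the variables of $S_{\ell,j}$ are $0$ and the other
variables of $W_\ell$ are $1$.
\end{itemize}
Let $U_\ell$ be the upward closure of the two floors; it contains all three pieces. A fixed
typical $x$ lies in a given piece with probability at most $(1/2+1/w)^w\le8\cdot2^{-w}$, and it
lies in $U_\ell$ with probability at most $16\cdot2^{k-w}$.

Draw independent uniform bits $b_{\ell,1}$. Set $b_{\ell,2}=b_{\ell,1}$ in $\Dyes$ and
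$b_{\ell,2}=1-b_{\ell,1}$ in $\Dno$. Floor $j$ of $\ell$ is \emph{active} if $b_{\ell,j}=1$. Define
\[
f(x,z)=\begin{cases}
1&\text{if $x$ is typical and lies in an active floor;}\\
0&\text{if $x$ is typical and lies in a roof but in no active floor;}\\
1-z&\text{otherwise, in which case we call $x$ \emph{blank}.}
\end{cases}
\]

\begin{lemma}\label{lem:adist}
With probability at least $0.99$, $f\sim\Dyes$ has $\dist(f,\Mono)\le1/2-0.48\mu$. With
probability at least $0.99$, $f\sim\Dno$ has $\dist(f,\Mono)\geq1/2-0.01\mu$.
\end{lemma}

\begin{proof}
Call a point in a piece of $\ell$ \emph{spoiled} if it is not typical or if it lies in $U_{\ell'}$
for some $\ell'\neq\ell$. Let $\omega$ be the mass of the spoiled points, summed over all pieces.
By Hoeffding's inequality, only an $o(1)$ fraction of each piece is not typical. So
\[
\E\omega\le o(\mu)+L^2\cdot24\cdot2^{-w}\cdot16\cdot2^{k-w}=o(\mu)+384\cdot2^k\mu^2\le10^{-4}\mu,
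\]
and $\omega\le\mu/100$ with probability at least $0.99$. Assume that this holds. Let $\mu_1$ be
the sum of the masses of the active floors. The non-blank points have mass between
$\mu+\mu_1-\omega$ and $\mu+\mu_1$.

In $\Dyes$, let $g(x,z)$ indicate that $x\in U_\ell$ for some $\ell$ whose floors are active. This
monotone function differs from $f$ on half of the blank mass. Every other disagreement is at a
spoiled point or in a roof whose floors are active, and such roofs have mass at most $\mu_1/2$.
Hence
\[
\dist(f,g)\le\tfrac12(1-\mu-\mu_1+\omega)+\tfrac12\mu_1+\omega\le\tfrac12-0.48\mu .
\]

In $\Dno$, each $\ell$ has exactly one active floor, so $\mu_1=\mu$. Match $(x,0)$ with $(x,1)$
for every blank $x$. Match each point of an active floor with the point of its roof obtained by
raising the $k$ variables of $S_{\ell,j}$, and discard the pairs that have a spoiled end. The
remaining pairs are disjoint and violated. A monotone function must differ from $f$ on each of
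them, so $\dist(f,\Mono)\geq\frac12(1-2\mu)+\mu-\omega\geq\frac12-0.01\mu$.
\end{proof}

\begin{lemma}\label{lem:aindist}
An adaptive algorithm with $q\le\sqrt N/10$ queries distinguishes $\Dyes$ from $\Dno$ with
advantage at most $0.03$.
\end{lemma}

\begin{proof}
We may assume that the algorithm is deterministic, and we give it a stronger oracle. On a typical
$x$ the oracle names every piece containing $x$, reveals the corresponding terms $W_\ell$, and
reveals the bit of every floor containing $x$. On other points it reveals nothing. This
information determines $f(x,z)$.

Let $\Bad$ be the event that both floors of some $\ell$ are named during the execution. A
transcript without $\Bad$ reveals at most one bit from each pair. It therefore has the same
probability under $\Dyes$, under $\Dno$, and under the distribution in which all $2L$ bits are
independent. It suffices to bound $\Pr[\Bad]$ under this last distribution.

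Call $\ell$ \emph{touched} once one of its pieces has been named. Given a partial transcript, the
triples $(W_\ell,S_{\ell,1},S_{\ell,2})$ remain independent. An untouched triple is conditioned
only on missing the earlier typical queries, an event of probability at least
$1-24q2^{-w}\geq1/2$. So the next query touches it with probability at most $48\cdot2^{-w}$. The
expected number of touched indices is thus at most $48q\mu\le q$.

The two floors of $\ell$ are disjoint. So $\Bad$ requires a query to land in a floor that has not
yet been named and whose index is already touched. For such a floor $W_\ell$ is known, and each
query is consistent with at most one value of $S_{\ell,j}$. Thus $S_{\ell,j}$ is uniform over at
least $N-q$ remaining values, and the next query lands in the floor with probability at most
$1/(N-q)$. Summing over queries and floors gives $\Pr[\Bad]\le2q^2/(N-q)\le0.03$.
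\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:adaptive}]
Let $\eps_1=1/2-0.48\mu$ and $\eps_2=1/2-0.01\mu$, so that $\eps_2-\eps_1\geq\gamma$. By
Lemma~\ref{lem:adist}, a tester distinguishes $\Dyes$ from $\Dno$ with advantage at least
$1/3-0.02$. By Lemma~\ref{lem:aindist}, it makes more than
$\sqrt N/10=n^{\Omega(\log(1/\gamma))}$ queries.
\end{proof}

\section{Discussion}

\paragraph{The Remaining Gaps for Non-Adaptive Testers.}
The exponents in Theorem~\ref{thm:main} differ by a factor of $\log n$, which comes from the
$\poly(n)$ branching in each step of the descent. We do not know whether it can be removed. Our
bounds also separate when $\eps_1/\eps_2$ tends to $1$. For estimation with additive error
$\gamma\geq1/\sqrt n$, the exponent lies between $\Omega(n^{1/4}/\sqrt\gamma)$ and
$O(n^{1/4}\log n/\gamma)$.

\paragraph{Adaptive Testers.}
For a small constant gap $\gamma$, the adaptive query complexity of tolerant monotonicity testing
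now lies between $n^{\Omega(\log(1/\gamma))}$ and $2^{\widetilde O(n^{1/4})}$. The distributions
behind Theorem~\ref{thm:lower} will not close this gap, because an adaptive tester can discover
the set $A$ of a gadget. Whether adaptivity helps, and in particular whether $n^{O_\gamma(1)}$
adaptive queries suffice, remains open.

\end{document}
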